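\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}

\newcommand{\PH}{\mathrm{PH}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cI}{\mathcal I}
\newcommand{\bQ}{\mathbf Q}

\begin{document}

\title[Open and dense finiteness of measures of maximal entropy]{Finitely Many Measures of Maximal Entropy for an Open and Dense Set of Partially Hyperbolic Diffeomorphisms}
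\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among the partially hyperbolic diffeomorphisms with one-dimensional center of any closed manifold, we find a set that is $C^1$-open and $C^r$-dense for every $1\le r\le\infty$, and whose $C^{1+}$ elements have finitely many ergodic measures of maximal entropy. These measures are hyperbolic, their number is upper semicontinuous, and the diffeomorphisms are strongly positively recurrent. Mongez and Pacifico proved finiteness when the stable and unstable entropies differ, a condition that is open but not dense. The main step here is that, generically, no measure has both its stable and its unstable entropy equal to the topological entropy. We assume no dynamical coherence, transitivity or accessibility.
\end{abstract}

\maketitle

\section{Introduction}

By the variational principle, the topological entropy $h(f)$ of a diffeomorphism is the supremum of the entropies $h_\mu(f)$ of its invariant probability measures. A measure attaining the supremum is a \emph{measure of maximal entropy} (m.m.e.). Uniformly hyperbolic systems have finitely many ergodic m.m.e., by the work of Sinai, Margulis, Bowen and Ruelle. Buzzi, Crovisier and Sarig \cite{BCS22} proved the same for $C^\infty$ surface diffeomorphisms with positive entropy.

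Let $\PH^r$ be the space of $C^r$ partially hyperbolic diffeomorphisms of a closed manifold $M$ with splitting $E^s\oplus E^c\oplus E^u$ and $\dim E^c=1$. Its elements have m.m.e., but may have infinitely many ergodic ones: the product of an Anosov map with the identity of the circle is an example. Finiteness has been established in classes where the center foliation is well understood. Rodriguez Hertz, Rodriguez Hertz, Tahzibi and Ures \cite{HHTU12} treated accessible systems with compact center leaves in dimension three. Buzzi, Fisher and Tahzibi \cite{BFT22}, and Crovisier and Poletti \cite{CP22}, treated perturbations of time-one maps of Anosov flows. Gan, Tong and Yang \cite{GTY25} extended results of this kind to the $C^1$ category.

Outside such classes, the known results assume that the center exponent is under control. Mongez and Pacifico \cite{MP24} proved that $f\in\PH^{1+}$ has finitely many ergodic m.m.e.\ if its unstable and stable entropies $h^u(f)$ and $h^s(f)$ differ, and that their number is then upper semicontinuous. Together with Poletti \cite{MPP25}, they obtained finiteness when the exponents of all m.m.e.\ are bounded away from zero, and verified this on an open and dense set of certain skew products. The condition $h^u\ne h^s$ is not dense, since it fails on a whole neighborhood of the product above. We show that its conclusions nevertheless hold on an open and dense set.

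\begin{mainthm}
There is a $C^1$-open set $\cU\subset\PH^1$ such that $\cU\cap\PH^r$ is $C^r$-dense in $\PH^r$ for every $r\in\{1,2,\dots,\infty\}$, and every $C^{1+}$ diffeomorphism $f\in\cU$ has the following properties.
\begin{enumerate}
\item $f$ has finitely many ergodic m.m.e., and all of them are hyperbolic.
\item Every $C^{1+}$ diffeomorphism sufficiently $C^1$-close to $f$ has at most as many ergodic m.m.e.\ as $f$.
\item $f$ is strongly positively recurrent.
\end{enumerate}
The set $\cU$ contains every $f\in\PH^{1+}$ with $h^u(f)\neq h^s(f)$.
\end{mainthm}

Strong positive recurrence (SPR) was introduced in \cite{BCS25} and is recalled in Section~\ref{s.prelim}. By the results of that paper, each ergodic m.m.e.\ of $f$ is exponentially mixing up to a period, and satisfies large deviations and the almost sure invariance principle for H\"older observables. As in \cite{MP24}, we do not claim finiteness for the elements of $\cU$ that are only $C^1$.

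\subsection{An entropy gap}
Let $h^u_\mu$ and $h^s_\mu$ be the entropies of $\mu$ along the strong foliations, and put
\[
h^{su}(f)=\max_\mu\ \tfrac12\big(h^u_\mu(f)+h^s_\mu(f)\big)\le h(f).
\]
The inequality is strict exactly when no \emph{single} measure satisfies $h^u_\mu=h^s_\mu=h(f)$. In particular it is strict when $h^u(f)\ne h^s(f)$. Write $N^+_{\max}(f)$ and $N^-_{\max}(f)$ for the numbers of ergodic m.m.e.\ whose center exponent $\lambda_c$ is positive and negative, respectively.

\begin{thmA}\label{t.A}
Let $f\in\PH^{1+}$ satisfy $h^{su}(f)<h(f)$. There are $\chi>0$ and a $C^1$ neighborhood of $f$ in which every $C^{1+}$ diffeomorphism $g$ satisfies:
\begin{enumerate}
\item[(a)] $h^{su}(g)<h(g)$, and $|\lambda_c(\mu)|>\chi$ for every ergodic $\mu$ with $h_\mu(g)>h(g)-\chi$;
\item[(b)] $N^\pm_{\max}(g)\le N^\pm_{\max}(f)<\infty$;
\item[(c)] $g$ is SPR.
\end{enumerate}
Moreover, $h:\PH^{1+}\to\mathbb R$ is continuous at $f$ for the $C^1$ topology.
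\end{thmA}

The proof adapts arguments of \cite{MP24,MPP25,BCS25}. Both signs of the center exponent may occur among the m.m.e.

\subsection{Density of the gap}
The principal new result is the following.

\begin{thmA}\label{t.B}
For every integer $r\ge2$, the inequality $h^{su}(f)<h(f)$ holds on a residual subset of $\PH^r$.
\end{thmA}

Maximality is essential in this statement. Every ergodic measure with zero center exponent satisfies $h^u_\mu=h^s_\mu=h_\mu$, and such measures can exist robustly with positive entropy.

\subsection{Robustly transitive diffeomorphisms}
A recent theorem of Crovisier and Potrie \cite{CP26} turns finiteness into an explicit bound.

\begin{corA}\label{c.C}
In a $C^1$-open and dense subset of the robustly transitive elements of $\PH^1$, every $C^{1+}$ diffeomorphism has at most two ergodic m.m.e. If there are two, their center exponents have opposite signs.
\end{corA}

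\subsection{Sketch of the proof of the Main Theorem}
Theorem~\ref{t.A} gives openness. For density, let $f$ be generic and suppose that an ergodic $\mu$ has $h^u_\mu=h^s_\mu=h:=h(f)$.

\begin{enumerate}
\item A random perturbation rules out $m$ unstable and $m$ stable leaves that almost meet pairwise. Such a grid imposes $m^2$ conditions but has only $O(m)$ degrees of freedom. It follows that typical strong leaves do not meet, and that $\mu$ is spread out in the center direction.
\item We count the center arcs that lie in a small box at times $0$ and $n$, allowing them to be long in between. Step (1) lets us concatenate them, so there are $O(e^{nh})$ of them.
\item This bound shows that the conditionals of $\mu$ on both strong foliations are Margulis measures, bounded above and below on an open set. It also shows that no strong leaf meets a positive measure set of leaves of the other foliation.
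\item The open set contains a hyperbolic periodic orbit. Its contraction or expansion along the center produces a leaf of the kind excluded in (3).
\end{enumerate}

Several ideas are borrowed. The identity $h^u_\mu=h^s_\mu=h_\mu$ is the entropy form of the invariance principle of Tahzibi and Yang \cite{TY19}. Step (1) combines the K\H ov\'ari--S\'os--Tur\'an argument \cite{KST54} with a parameter count in the spirit of Tsujii \cite{Tsu05}; a different generic non-integrability property appears in \cite{CPS20}. Bounding a number of orbits by concatenation goes back to Bowen \cite{Bow74}. Step (3) uses a series of Patterson's type \cite{Pat76} and the convexity argument of Ledrappier and Strelcyn \cite{LS82}; for other constructions of Margulis measures see \cite{BFT22,BSYY26}.

\subsection*{Organization of the paper}
Section~\ref{s.prelim} collects known results, and Section~\ref{s.gap} proves Theorem~\ref{t.A}. Sections~\ref{s.generic}, \ref{s.count} and \ref{s.margulis} carry out steps (1), (2) and (3). Section~\ref{s.end} completes the proofs.

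\section{Preliminaries}\label{s.prelim}

\subsection{Partially hyperbolic systems}
The bundles $E^s$, $E^c$, $E^u$ are nonzero. We use an adapted metric in which they are almost orthogonal and, at every point,
\[
\|Df|_{E^s}\|<\min\{1,\|Df|_{E^c}\|\},\qquad \max\{1,\|Df|_{E^c}\|\}<\|(Df|_{E^u})^{-1}\|^{-1}.
\]
The strong leaves are $W^s(x)$ and $W^u(x)$, and $W^{s}_\delta(x)$, $W^{u}_\delta(x)$ are their closed intrinsic balls. Statements about unstable objects have stable versions, obtained from $f^{-1}$. The letters $C$ and $c$ denote positive constants that may change from line to line.

For nearby points write $v=\exp_x^{-1}y=v^s+v^c+v^u$. The pair $(x,y)$ has \emph{type $u$} if $|v^u|\ge|v|/100$, and \emph{type $s$} if $|v^s|\ge|v|/100$. It is \emph{vertical} if it has neither type.

\begin{lemma}\label{l.track}
Every $f\in\PH^1$ has a $C^1$ neighborhood $\cN$, with constants $\delta_0,C_0>0$, $\theta\in(0,1)$ and $\Theta>1/\theta$, such that each $g\in\cN$ satisfies $\|Dg^{\pm1}\|\le\Theta$ and the following, where $W^u_\loc=W^u_{3\delta_0}$.
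\begin{enumerate}
\item[(a)] Suppose $d(g^{-k}x,g^{-k}y)\le\delta\le\delta_0$ for $0\le k\le N$, and $(g^{-N}x,g^{-N}y)$ has type $u$. Then $d(g^{-N}x,g^{-N}y)\le C_0\theta^N$ and $d(y,W^u_{3\delta}(x))\le C_0\theta^N$.
\item[(b)] If $d(x,x')\le\Theta^{-4N}$, then $W^u_{\delta_0/2}(x')$ lies within $C_0\theta^N$ of $W^u_\loc(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual graph transform estimate \cite{HPS77}. In exponential charts along the orbit of $x$, the map $g$ is $C^1$-close to its block diagonal derivative, and the local unstable leaf is the graph of a function $\psi_k$. If $v_k$ represents the orbit of $y$, each forward step expands $|v_k^u|$ uniformly and, by domination, contracts $|v_k^{cs}-\psi_k(v_k^u)|/|v_k^u|$ uniformly. This proves (a). In (b) we may assume that $N$ is large and consider only $y\in W^u_{\delta_0/2}(x')$ with $d(y,x')\ge\theta^N$. At time $-N$, its distance to the orbit of $x'$ is at least $\Theta^{-2N}$, while the orbits of $x$ and $x'$ are $\Theta^{-3N}$-close. So (a) applies.
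\end{proof}

We take $\delta_0$ so small that, at the scales considered, local leaves are almost flat and their intrinsic distance is at most twice the ambient one.

A \emph{center arc} is a compact arc tangent to $E^c$. Such arcs pass through every point, but need not be unique. The union of the local stable leaves through a short center arc is an embedded $C^1$ manifold tangent to $E^{cs}=E^c\oplus E^s$; see \cite[Proposition 3.4]{BBI04}, and \cite[Section 2]{GS22} for the present generality.

For each integer $r\geq 2$, a generic $f\in\PH^r$ satisfies:
\begin{equation}\label{e.per}
\text{all periodic points are hyperbolic, and they are dense in the nonwandering set.}
\end{equation}
This follows from the Kupka--Smale theorem and the $C^r$ closing lemma of Gan and Shi \cite[Theorem A]{GS22}.

\subsection{Unstable entropy}
An ergodic $\mu$ admits a measurable partition $\xi$ with $f^{-1}\xi\ge\xi$ such that, for almost every $x$, the atom $\xi(x)$ is a neighborhood of $x$ in $W^u(x)$ of uniformly bounded diameter. The atoms $(f^{-k}\xi)(x)$ then shrink to $x$, and the atoms $(f^k\xi)(x)$ eventually contain any compact subset of $W^u(x)$. One has $H_\mu(f^{-k}\xi\mid\xi)=k\,h^u_\mu(f)$. We use the following facts from \cite{LS82,HHW17,Yan21}.

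\begin{itemize}
\item $h^u_\mu\le h_\mu$, and $h_\mu^u$ is the average of its values on the ergodic components.
\item $(f,\mu)\mapsto h^u_\mu(f)$ is upper semicontinuous for the $C^1$ and weak-$*$ topologies.
\item $h^u(f)=\max_\mu h^u_\mu(f)$, and every compact disc $L$ in an unstable leaf satisfies
\begin{equation}\label{e.vol}
\limsup_n\tfrac1n\log\vol(f^nL)\le h^u(f)\le h(f).
\end{equation}
\end{itemize}
In particular $h(f)>0$. If $f$ is $C^{1+}$ and $\mu$ is ergodic, the Ledrappier--Young formula \cite{LY85,Bro22} gives
\begin{equation}\label{e.LY}
h_\mu\le h^u_\mu+\max\{\lambda_c(\mu),0\},\qquad h_\mu\le h^s_\mu+\max\{-\lambda_c(\mu),0\}.
\end{equation}
Hence $h(f)=\max\{h^u(f),h^s(f)\}$, and m.m.e.\ exist.

Let $B^\pm_n(x,\delta)=\{y:d(f^{\pm k}x,f^{\pm k}y)\le\delta\text{ for }0\le k<n\}$. For ergodic $\mu$, the measure of these balls decays, and the first return time to them grows, at exponential rates whose lower limits tend to $h_\mu$ as $\delta\to0$ \cite{BK83,DW04,Var09}. At each fixed scale the rates are almost everywhere constant, by ergodicity. So if $h_\mu>0$, there are $\delta\in(0,\delta_0)$ and $\kappa_0>0$ such that, for almost every $x$ and all large $n$,
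\begin{equation}\label{e.BK}
\mu(B^\pm_n(x,5\delta))\le e^{-\kappa_0n},\qquad f^{\pm k}x\notin B^\pm_n(x,5\delta)\quad(1\le k\le n^2).
\end{equation}

\subsection{Hyperbolic measures and homoclinic classes}
Let $f$ be $C^{1+}$, and let $W^-$ and $W^+$ denote Pesin stable and unstable manifolds. For hyperbolic ergodic measures, $\mu_1\preceq\mu_2$ means that $W^+(x)$ meets $W^-(y)$ transversally for all $x$ and $y$ in sets of positive $\mu_1$ and $\mu_2$ measure, respectively. The \emph{homoclinic relation} $\mu_1\sim\mu_2$ means $\mu_1\preceq\mu_2\preceq\mu_1$. Periodic orbits are identified with their measures. We need two results.

\begin{itemize}
\item Each hyperbolic ergodic measure is related to a hyperbolic periodic orbit $\cO$. At most one ergodic m.m.e.\ is related to $\cO$, and its support is the homoclinic class of $\cO$, hence is contained in $\overline{W^+(\cO)}$ \cite{BCS22,Ova18}.
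\item The entropy of a hyperbolic ergodic measure is approximated by the entropy of horseshoes \cite{Kat80,ACW21}. So $h$ is $C^1$ lower semicontinuous at $f$ if $f$ has a hyperbolic ergodic m.m.e.
\end{itemize}

A \emph{$(\chi,\eps)$-Pesin block} is a set $\Lambda$ with a splitting $E^-\oplus E^+$ along its orbits and a constant $K$ such that
\[
\|Df^{\pm k}|_{E^\mp(f^ny)}\|\le Ke^{-\chi k+\eps|n|}\qquad(y\in\Lambda,\ n\in\mathbb Z,\ k\ge0).
\]
The map $f$ is \emph{SPR} \cite{BCS25} if there is $\chi>0$ with this property: for each $\eps>0$ there are a Borel $(\chi,\eps)$-Pesin block $\Lambda$, $h_0<h(f)$ and $\tau>0$ such that $\nu(\Lambda)>\tau$ for all ergodic $\nu$ with $h_\nu>h_0$.

\section{Consequences of $h^{su}(f)<h(f)$}\label{s.gap}

In this section $f\in\PH^{1+}$ satisfies $h^{su}(f)<h(f)$, and $g_n\in \PH^{1+}$ converges to $f$ in the $C^1$ topology.

\begin{lemma}\label{l.limit}
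Let $\mu_n$ be ergodic for $g_n$, with $\lambda_c(\mu_n)<0$, $h_{\mu_n}(g_n)\to h(f)$ and $\mu_n\to\mu$. Then almost every ergodic component of $\mu$ is an m.m.e.\ with negative center exponent.
\end{lemma}

\begin{proof}
By \eqref{e.LY}, $h^u_{\mu_n}=h_{\mu_n}$. By semicontinuity, $h^u_\mu(f)=h(f)$. So almost every component $\nu$ has $h^u_\nu=h_\nu=h(f)$. The gap forces $h^s_\nu<h_\nu$, and then \eqref{e.LY} gives $\lambda_c(\nu)<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.A}]
(a) Adding the inequalities \eqref{e.LY} gives $|\lambda_c(\mu)|\ge2(h_\mu(g)-h^{su}(g))$. Thus the ergodic m.m.e.\ of $f$ are hyperbolic, and $h$ is lower semicontinuous at $f$. The functions $h^{su}$ and $h=\max\{h^u,h^s\}$ are upper semicontinuous. This proves (a) and the continuity of $h$.

(b) It suffices to treat negative exponents. For each ergodic m.m.e.\ $\nu$ of $f$ with $\lambda_c(\nu)<0$, fix a periodic orbit $\cO_\nu\sim\nu$, and let $\cO_\nu(g)$ be its continuation. Let $\mu_n$ be ergodic m.m.e.\ of $g_n$ with negative center exponent. We claim that, along a subsequence, $\mu_n\sim\cO_\nu(g_n)$ for a fixed $\nu$.

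Put $\Lambda_n=\{x:\|Dg_n^k|_{E^c(x)}\|\le e^{-k\chi/2}\text{ for all }k\ge0\}$. By (a) and the Pliss lemma, $\mu_n(\Lambda_n)\ge c$. The points of $\Lambda_n$ have stable discs of uniform size tangent to $E^{cs}$. For both facts see \cite[Section 4]{MP24}. We may assume that $\mu_n\to\mu$ and $\mu_n|_{\Lambda_n}\to\mu'$, so that $0\neq\mu'\le\mu$.

By Lemma~\ref{l.limit}, there are $x\in\supp\mu'$ and $\nu$ such that $x\in\supp\nu\subset\overline{W^+(\cO_\nu)}$ and $W^u(x)$ meets $W^-(\cO_\nu)$ transversally. Take a small neighborhood $U$ of $x$ and $n$ large. Then $\mu_n(\Lambda_n\cap U)>0$, and the $g_n$-unstable leaves through $U$ meet $W^-(\cO_\nu(g_n))$ transversally. Also, $W^+(\cO_\nu(g_n))$ is a union of strong unstable leaves and meets $U$, so it crosses the stable discs of all points of $\Lambda_n\cap U$. This proves the claim.

Each periodic orbit is related to at most one ergodic m.m.e. The claim with $g_n=f$ therefore gives $N^-_{\max}(f)<\infty$. If $N^-_{\max}(g_n)>N^-_{\max}(f)$ for all $n$, we can choose $\mu_n$ related to none of the orbits $\cO_\nu(g_n)$, which contradicts the claim.

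(c) By (a), it suffices to consider $g=f$. Decrease $\chi$ so that $3\chi$ is below the rates on $E^s$ and $E^u$, and below $|\lambda_c|$ for all ergodic m.m.e. Fix $0<\eps<\chi$ and a small $\eps'>0$. For large $N$, the closed set
\[
Z=\{x:\|Df^N|_{E^{cs}(x)}\|\ge e^{-2\chi N}\}
\]
has measure less than $\eps'$ for each of the finitely many ergodic m.m.e.\ with $\lambda_c<0$. By Lemma~\ref{l.limit}, the same holds for every ergodic $\nu$ with $\lambda_c(\nu)<0$ and entropy close to $h(f)$.

Let $\Lambda^-$ be the set of $y$ that visit $Z$ at most $10\eps'(2n+1)$ times during $[-n,n]$, for every $n\ge0$. The maximal ergodic inequality gives $\nu(\Lambda^-)>1/2$. Split an orbit segment into blocks of length $N$, using the best of the $N$ possible offsets. For $y\in\Lambda^-$ this gives
\[
\log\|Df^k|_{E^{cs}(f^ny)}\|\le-2\chi k+C\eps'(|n|+k)+CN,
\]
where $C$ does not depend on $\eps'$ or $N$. So $\Lambda^-$ is a $(\chi,\eps)$-Pesin block when $C\eps'<\eps$. Its union with the corresponding block for $f^{-1}$ proves (c).
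\end{proof}

\section{Strong leaves of generic diffeomorphisms}\label{s.generic}

\begin{prop}\label{p.generic}
Let $r\ge2$ be an integer. For generic $f\in\PH^r$, every ergodic $\mu$ with $h_\mu>0$ has the following properties.
\begin{enumerate}
\item[(a)] For some $\delta>0$, one has $W^u_\delta(x)\cap W^s_\delta(y)=\emptyset$ for $\mu\times\mu$-almost every $(x,y)$.
\item[(b)] Every set of positive measure contains vertical pairs at arbitrarily small distance.
\end{enumerate}
\end{prop}

It is enough to work in one neighborhood $\cN\cap\PH^r$ given by Lemma~\ref{l.track}. Let $d_0=\dim M$. For an integer $b\ge2$ and a small $\rho>0$, put
\[
R=\rho^{1/b},\qquad \eta=\rho^{\,r+d_0+2},\qquad N=\lceil\log\eta/\log\theta\rceil .
\]
Choose $L$ such that $\rho^L\le\Theta^{-4N}$ for all small $\rho$, and an integer $m>3d_0L$. Neither depends on $b$ or $\rho$.

A \emph{$(b,\rho)$-grid} for $g$ consists of a point $o$ and points $x_i,y_j,z_{ij}\in\overline B(o,R)$, $1\le i,j\le m$, such that:
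\begin{enumerate}
\item[(G1)] $z_{ij}$ is within $\eta$ of both $W^u_\loc(x_i)$ and $W^s_\loc(y_j)$;
\item[(G2)] the $z_{ij}$ are at distance at least $\rho$ from each other and from all the $x_k$;
\item[(G3)] $g^{-k}x_i$ and $g^ky_j$ are at distance at least $20R$ from $o$, for $1\le k\le N$.
\end{enumerate}

\subsection{Removing grids}

\begin{lemma}\label{l.grid}
A generic $f\in\cN\cap\PH^r$ has, for every $b$, no $(b,\rho)$-grid for some arbitrarily small values of $\rho$.
\end{lemma}

\begin{proof}
Having a $(b,\rho)$-grid is a closed condition. So it suffices to find, for given $f$ and $b$, maps without $(b,\rho)$-grids that converge to $f$ in $C^r$ as $\rho\to0$.

Let $\mathcal Z$ be a maximal $\rho/100$-separated subset of $M$. For $w\in\mathcal Z$, take a vector field $X_w$ supported in $B(w,\rho/10)$, with $C^k$ norm $O(\rho^{-k})$ for $k\le r$. We require that on $B(w,\rho/20)$, in the exponential chart at $w$, it equal a constant unit vector of $E^c_f(w)$. Define
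\[
\phi_t(x)=\exp_x\Big(\rho^{r+1}\sum_{w}t_wX_w(x)\Big),\qquad g_t=\phi_t\circ f,
\]
where the $t_w$ are independent and uniform in $[-1,1]$. The supports have bounded overlap, so $\phi_t$ is $O(\rho)$-close to the identity in $C^r$.

Suppose $g_t$ has a grid. Move $o,x_i,y_j$ to nearest points of a fixed $\rho^L$-dense set of cardinality $O(\rho^{-d_0L})$, and choose $w_{ij}\in\mathcal Z$ within $\rho/100$ of $z_{ij}$. Call $(o,x_i,y_j,w_{ij})$ a \emph{datum}. Its points lie in $B(o,2R)$, and the $w_{ij}$ are at distance at least $\rho/2$ from each other and from the $x_k$. There are $O(\rho^{-(2m+1)d_0L-d_0m^2})$ data. By Lemma~\ref{l.track}(b), $g_t$ \emph{realizes} the datum, meaning that (G3) holds with $19R$ in place of $20R$, and (G1) holds with $C\eta$ in place of $\eta$ for some $z_{ij}\in B(w_{ij},\rho/50)$.

Fix a datum. Suppose that $g=g_t$ and $g'=g_{t'}$ both realize it, with points $z_{ij}$ and $z'_{ij}$, and that $t$ and $t'$ differ only in the coordinates $w_{ij}$. Then $g'=\psi\circ g$, where $\psi=\phi_{t'}\circ\phi_t^{-1}$ is supported in $B(o,3R)$ and fixes each $x_i$. By (G3), for $1\le k\le N$,
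\[
g^k=g'^k\ \text{ on }W^s_{9R}(y_j;g'),\qquad g^{-k}\circ\psi^{-1}=g'^{-k}\ \text{ on }W^u_{9R}(x_i;g').
\]
By Lemma~\ref{l.track}(a), $z'_{ij}$ is therefore within $C\eta$ of $W^s_\loc(y_j;g)$, and $\psi^{-1}z'_{ij}$ is within $C\eta$ of $W^u_\loc(x_i;g)$. The point $z_{ij}$ is within $C\eta$ of both leaves.

It follows that, in the chart at $w_{ij}$, the vector $z'_{ij}-\psi^{-1}z'_{ij}$ is the sum of a vector almost parallel to $E^s$, a vector almost parallel to $E^u$, and an error $O(\eta)$. But it is almost parallel to $E^c$, with length comparable to $\rho^{r+1}|t'_{w_{ij}}-t_{w_{ij}}|$. Hence $|t'_{w_{ij}}-t_{w_{ij}}|\le C\rho^{d_0+1}$ for all $i,j$.

By Fubini's theorem, each datum is realized with probability $O(\rho^{(d_0+1)m^2})$. So $g_t$ has a grid with probability $O(\rho^{m^2-(2m+1)d_0L})$, which tends to zero.
\end{proof}

\subsection{Measuring near intersections}
Let $f$ be as in Lemma~\ref{l.grid}, and let $\mu$ be ergodic with $h_\mu>0$. Take $\delta$ as in \eqref{e.BK}. Let $A_\ell$ be the set of points that satisfy \eqref{e.BK} for all $n\ge\ell$, and put
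\[
\cI(\eta)=\{(x,y):d(W^u_\delta(x),W^s_\delta(y))\le\eta\}.
\]

\begin{lemma}\label{l.incid}
There is $\kappa>0$ such that, for every $\ell$, the inequality $(\mu\times\mu)(\cI(\eta)\cap A_\ell^2)\le\eta^\kappa$ holds for some arbitrarily small values of $\eta$.
\end{lemma}

\begin{proof}
Let $n(t)=\lfloor\log(\delta/t)/\log\Theta\rfloor$. Points at distance at most $t$ stay $\delta$-close for $n(t)$ iterates in both directions. So if $W^u_\delta(x')$ comes within $3\rho$ of $W^u_\delta(x)$, then $x'\in B^-_{n(3\rho)}(x,3\delta)$. For $x\in A_\ell$ and small $\rho$, such points $x'$ have measure at most $\rho^{\kappa_1}$, with $\kappa_1>0$ independent of $\ell$. The same holds for stable leaves.

Fix $b\ge2$ with $(d_0+2)m^2/b<\kappa_1$, and a small $\rho$ for which there is no $(b,\rho)$-grid. We show that $(\mu\times\mu)(\cI(\eta)\cap A^2_\ell)\le R$. Since $R$ is a fixed power of $\eta$, this proves the lemma.

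Suppose not. Cover $M$ by $O(R^{-d_0})$ balls of radius $R/2$. For one of them, $B(o,R/2)$, there is a set $\cI'\subset A_\ell^2$ of measure at least $R^{d_0+2}$ such that each $(x,y)\in\cI'$ has a point $z(x,y)\in W^u_\delta(x)\cap B(o,R/2)$ within $\eta$ of $W^s_\delta(y)$. Two applications of Jensen's inequality give
\[
\mu^{2m}\{(\bar x_i,\bar y_j)\in\cI'\text{ for all }i,j\}\ge R^{(d_0+2)m^2}>2m^2\rho^{\kappa_1}.
\]
So we can choose such a tuple in which the discs $W^u_\delta(\bar x_i)$ are more than $3\rho$ apart, and so are the discs $W^s_\delta(\bar y_j)$.

The points $z_{ij}=z(\bar x_i,\bar y_j)$ are then $\rho$-separated. Choose $y_j\in W^s_\delta(\bar y_j)$ within $\eta$ of $z_{1j}$. Since $R\gg\rho$, we can also choose $x_i\in W^u_{R/4}(z_{i1})$ at distance at least $\rho$ from all the $z_{kl}$. Conditions (G1) and (G2) hold.

If $d(f^{-k}x_i,o)<20R$ for some $1\le k\le N$, then $d(f^{-k}x_i,x_i)\le21R$. Hence $f^{-k}\bar x_i\in B^-_{n}(\bar x_i,5\delta)$ with $n=n(21R)$. This contradicts \eqref{e.BK}, because $N\le n^2$ for small $\rho$. The same argument applies to $y_j$. So (G3) holds and we have a grid, a contradiction.
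\end{proof}

\begin{proof}[Proof of Proposition \ref{p.generic}]
Part (a) is immediate from Lemma~\ref{l.incid}.

For (b), suppose that $A\subset A_\ell$ has positive measure and contains no vertical pair at distance at most $\delta'\le\delta/3$. Let $\cP$ be a finite partition of diameter at most $\delta'$, and $H=h_\mu(f,\cP)$. Fix an integer $K>2$ with $\theta^{K-2}\Theta^2\le\theta$. For large $n$, put $\cP^\pm=\bigvee_{k=0}^{Kn}f^{\mp k}\cP$.

Let $\eps>0$. By the theorems of Birkhoff and Shannon--McMillan--Breiman, and the pigeonhole principle, there are $k_\pm\in[n,2n]$ and $Z\subset A$ with $\mu(Z)\ge cn^{-2}$ such that every $z\in Z$ satisfies
\[
f^{\pm k_\pm}z\in A,\qquad \mu(\cP^\pm(z))\ge e^{-Kn(H+\eps)},\qquad \mu(\cP^-(z)\cap\cP^+(z))\le e^{-2Kn(H-\eps)}.
\]

Let $x,z\in Z$ lie in the same atom of $\cP^-$. At time $-k_-$ they do not form a vertical pair. If the pair has type $u$, Lemma~\ref{l.track}(a) gives $d(z,W^u_\delta(x))\le C_0\theta^n$. If it has type $s$, the same lemma for $f^{-1}$ bounds its distance by $C_0\theta^{(K-2)n}$, so that $d(x,z)\le C_0\theta^n$. Arguing in the same way with $\cP^+$, we obtain
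\[
(\cP^-(z)\cap Z)\times(\cP^+(z)\cap Z)\subset\cI(2C_0\theta^n)\qquad(z\in Z).
\]

Discard the points $z$ for which $\mu(\cP^\pm(z)\cap Z)<n^{-3}\mu(\cP^\pm(z))$ for one of the two signs. They have total measure at most $2n^{-3}$. For each remaining $z$, the rectangle above has measure at least $n^{-6}e^{-4Kn\eps}\mu(\cP^-(z)\cap\cP^+(z))$. Distinct pairs of atoms give disjoint rectangles. Therefore
\[
(\mu\times\mu)\big(\cI(2C_0\theta^n)\cap A_\ell^2\big)\ge cn^{-8}e^{-4Kn\eps}\quad\text{for all large }n.
\]
For small $\eps$ this contradicts Lemma~\ref{l.incid}.
\end{proof}

\section{Counting center arcs}\label{s.count}

In this section and the next, $f$ satisfies \eqref{e.per} and Proposition~\ref{p.generic}. We write $h=h(f)$ and assume that an ergodic measure $\mu$ satisfies
\begin{equation}\label{e.bad}
h^u_\mu(f)=h^s_\mu(f)=h.
\end{equation}

\subsection{Plaques and sheets}
Take coordinates $x=(x^u,x^c,x^s)$ centered at a point of $\supp\mu$, orthonormal on each bundle at that point, with norm $|x|=\max\{|x^u|,|x^c|,|x^s|\}$. Choose $R_0\ll\delta$ so that, on $\{|x|\le10R_0\}$, the three bundles have slope at most $10^{-4}$ with respect to the coordinate spaces. Let $\bQ=\{|x|<R_0/100\}$.

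For $x\in\bQ$, the \emph{unstable plaque} $W(x)$ is the piece of $W^u(x)$ through $x$ that is a graph over $\{|x^u|\le R_0\}$. Let $W^{1/2}(x)$ be its part over $\{|x^u|\le R_0/2\}$. Define the \emph{stable plaque} $V(x)$ similarly. Plaques of the same kind are equal or disjoint, and they vary continuously.

There is a unique pair of points $x'\in W(x)$ and $y'\in V(y)$ that differ only in the center coordinate. Put $\Delta(x,y)=x'^c-y'^c$. This function is continuous, vanishes exactly when $W(x)$ meets $V(y)$, and satisfies
\[
|\Delta(x,y)-(x^c-y^c)|\le10^{-2}\max\{|x^u-y^u|,|x^s-y^s|\}.
\]
Write $y\prec x$ if $x^c-y^c>\max\{|x^u-y^u|,|x^s-y^s|\}$. In that case $\Delta(x,y)>0$.

For a center arc $\gamma\subset\bQ$, consider the \emph{sheets} $V(\gamma)=\bigcup_{z\in\gamma}V(z)$ and $W(\gamma)=\bigcup_{z\in\gamma}W(z)$. The sheet $V(\gamma)$ is tangent to $E^{cs}$, and any two of its points are joined by an arc in a stable plaque followed by an arc in a slice $\{x^s=\mathrm{const}\}$. So it is a $10^{-2}$-Lipschitz graph over a region of the $(x^c,x^s)$ space. This has the following consequences, together with their versions for $W(\gamma)$.
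\begin{itemize}
\item A plaque $W(x)$ meets $V(\gamma)$ at most once, and it does meet it if $\Delta(x,\cdot)$ changes sign on $\gamma$.
\item The intersection point depends continuously on $x$, uniformly in $\gamma$.
\item The intersection persists when $x$ moves slightly, unless it lies on the stable plaque of an endpoint of $\gamma$.
\end{itemize}

Call $x\in\supp\mu\cap\bQ$ \emph{regular} if its forward orbit is dense in $\supp\mu$, and $x$ is a limit of points $y\succ x$ of $\supp\mu$, and also of points $y\prec x$ of $\supp\mu$. Almost every point of $\bQ$ is regular. Indeed, the points of the support with no $y\succ x$ in the support within distance $1/k$ form a set with no close vertical pairs. This set is null by Proposition~\ref{p.generic}(b), and the other side is handled in the same way.

For $y\in\bQ$ let $\Gamma(y)=\overline{\bigcup_{n\ge0}f^nW^{1/2}(y)}$. This set is forward invariant, so either it is null or it contains $\supp\mu$. Say that $y$ is \emph{blocked} if $\Gamma(y)$ is null. We distinguish two cases.

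\smallskip
\noindent\emph{Case 1.} Some open subset of $\bQ$ meets $\supp\mu$ and contains no blocked point. We choose a regular point $x_0$ in it.

\smallskip
\noindent\emph{Case 2.} The closure of the set of blocked points contains $\supp\mu\cap\bQ$. We choose any regular point $x_0$.

\smallskip
Translate the coordinates so that $x_0=0$, and put $Q_t=\{|x|<t\}$. Fix $t$ such that $Q_{100t}$ lies in $\bQ$, and in Case 1 contains no blocked point. Take a center arc $\gamma_0$ through $x_0$ from height $-20t$ to height $20t$, and define
\[
\widehat\Sigma=W(\gamma_0),\qquad \widehat D=V(\gamma_0),\qquad \Sigma=\widehat\Sigma\cap\overline Q_t,\qquad D=\widehat D\cap\overline Q_{3t}.
\]
For $x\in Q_{10t}$, the plaque $V(x)$ meets $\widehat\Sigma$ in one point $\pi(x)$, and $|\pi(x)|\le2|x|$. Likewise $W(x)$ meets $\widehat D$ in one point.

Below, $n$ is \emph{large} if $f^n$ shrinks stable plaques, and $f^{-n}$ shrinks unstable plaques, to a size negligible compared with the cubes in use. Then $f^nV(x)\subset V(f^nx)$ and $f^nW(x)\supset W(f^nx)$ whenever $x,f^nx\in Q_{10t}$.

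\subsection{Branches}
Let $B\subset Q_{t/100}$ be a neighborhood of $x_0$, and let $n$ be large. A \emph{branch of length $n$ through $B$} is a connected component $\gamma$ of $\Sigma\cap f^{-n}D$ that meets $B\cap f^{-n}B$.

By transversality, $\gamma$ and $f^n\gamma$ are center arcs. They stay in $\{|x^u|,|x^s|\le t/50\}$, so each endpoint $e$ of $\gamma$ satisfies
\begin{equation}\label{e.ends}
|e^c|=t\qquad\text{or}\qquad|(f^ne)^c|=3t.
\end{equation}
No condition is imposed on the intermediate iterates of $\gamma$. For distinct branches of length $n$, the sheets $V(\gamma)$ are disjoint, because each stable plaque meets $\widehat\Sigma$ only once. The sheets $W(f^n\gamma)$ are disjoint too. Moreover $f^nV(\gamma)\subset\widehat D$ and $f^{-n}W(f^n\gamma)\subset\widehat\Sigma$.

\begin{lemma}\label{l.concat}
Let $\emptyset\ne X\subset\bQ$. Suppose that for each $x\in X$ there is $k\le K$ such that $f^kW(x)$ contains $a$ distinct plaques $W(x')$ with $x'\in X$. Then $a\le e^{Kh}$. The same holds for stable plaques and $f^{-1}$.
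\end{lemma}

\begin{proof}
Since $f$ expands unstable volume, induction gives $\vol(f^{jK}W(x))\ge ca^j$. Now apply \eqref{e.vol}.
\end{proof}

\begin{prop}\label{p.count}
There are a neighborhood $B$ of $x_0$ and $C>0$ such that, for all large $n$, there are at most $Ce^{nh}$ branches of length $n$ through $B$.
\end{prop}

\begin{proof}
Choose $x_-\prec x_0\prec x_+$ in $\supp\mu\cap Q_{t/100}$. Choose open neighborhoods $B\ni x_0$ and $B_\pm\ni x_\pm$ in $Q_{t/100}$ such that $\pm\Delta>0$ on $B_\pm\times B$.

\smallskip
\emph{Case 1.} For every $y\in\overline Q_{4t}$, arbitrarily high iterates of $W^{1/2}(y)$ meet $B_+$. By compactness there is $K$ such that, for each such $y$, some $f^kW(y)$ with $k\le K$ contains a plaque $W(y')$ with $y'\in B_+$.

Let $\gamma$ be a branch with an endpoint at height $t$. Then $\Delta(y',\cdot)$ changes sign on $\gamma$, so $W(y')$ meets $V(\gamma)$ at a point $w_\gamma$. The points $f^nw_\gamma$ are distinct and lie in $\widehat D\cap Q_{4t}$. Hence their unstable plaques are distinct, and they are contained in $f^{n+k}W(y)$. By Lemma~\ref{l.concat}, there are at most $e^{(n+K)h}$ such branches. Branches with an endpoint at height $-t$ are treated in the same way, using $B_-$.

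For every other branch, \eqref{e.ends} shows that $f^n\gamma$ joins the heights $-3t$ and $3t$. So for each $y\in Q_{2t}$, the plaque $V(y)$ meets $W(f^n\gamma)$. The preimages of these intersection points are distinct points of $\widehat\Sigma\cap Q_{2t}$. By Lemma~\ref{l.concat} for $f^{-1}$, there are at most $e^{nh}$ such branches.

\smallskip
\emph{Case 2.} Choose blocked points $y_\pm\in B_\pm$, and put $\Gamma=\Gamma(y_+)\cup\Gamma(y_-)$. This set is compact, forward invariant and null. It misses $V(x_0)$, since otherwise it would contain the $\omega$-limit set of $x_0$, which is $\supp\mu$. Let $G$ be the path component of $x_0$ in the relatively open set
\[
\{y\in\widehat\Sigma\cap Q_{t/2}:V(y)\cap\Gamma=\emptyset\}.
\]
The functions $\Delta(y_\pm,\cdot)$ do not vanish on $G$, so they keep the signs they have at $x_0$. Hence $|y^c|\le t/10$ on $G$. Shrink $B$ so that $\pi(B)\subset G$.

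Let $\gamma$ be a branch through $B$, with $z\in\gamma\cap B\cap f^{-n}B$, and let $y\in G$. We claim that $V(y)$ meets $W(f^n\gamma)$ at a point whose $f^n$-preimage is in $G$.

Take a path $(y_\tau)_{0\le\tau\le1}$ in $G$ from $\pi(f^nz)$ to $y$. Let $[0,\tau_*]$ be the largest initial interval on which $V(y_\tau)$ meets $W(f^n\gamma)$, and call the intersection point $f^nw_\tau$. The path $w_\tau$ lies in $\widehat\Sigma$, at negligible distance from $\gamma$, and starts at $z\in G$. Since $f^nV(w_\tau)\subset V(y_\tau)$ and $\Gamma$ is forward invariant, $V(w_\tau)$ misses $\Gamma$. So $w_\tau$ stays in $G$ as long as it stays in $Q_{t/2}$. It cannot leave $Q_{t/2}$ sideways, because it is close to $\gamma$. It cannot leave vertically, because of the height bound on $G$.

Thus $|w_\tau^c|\le t/10$. Also $|f^nw_\tau|\le t$, because $y_\tau\in G$. By \eqref{e.ends}, $f^nw_{\tau_*}$ is not on the unstable plaque of an endpoint of $f^n\gamma$. The intersection therefore persists, so $\tau_*=1$ and the claim holds.

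Distinct branches give distinct points $w_1\in G$, and $V(w_1)\subset f^{-n}V(y)$. Lemma~\ref{l.concat} with $X=G$ bounds the number of branches by $e^{nh}$.
\end{proof}

Fix $t_1$ with $Q_{10t_1}\subset B$, and put $Q=Q_{t_1}$ and $Q'=Q_{t_1/10}$. If $w\in Q$ and $f^nw\in\widehat D\cap Q$ with $n$ large, then $\pi(w)$ lies on a branch through $B$. Distinct points $w$ of one unstable plaque give distinct branches. The symmetric statement holds too. So for every $x\in\bQ$ and all large $n$,
\begin{equation}\label{e.count}
\#\big(f^n(W(x)\cap Q)\cap\widehat D\cap Q\big)\le Ce^{nh},\qquad
\#\big(f^{-n}(V(x)\cap Q)\cap\widehat\Sigma\cap Q\big)\le Ce^{nh}.
\end{equation}
From here on, all arguments apply equally to $f$ and to $f^{-1}$.

\section{Margulis measures}\label{s.margulis}

\subsection{Construction}
Let $T\subset\widehat D\cap Q$ be a relatively open neighborhood of $x_0$. For $0<\eps\le 1$, define a measure on each unstable leaf by
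\[
\omega^T_\eps(E)=\eps\sum_{n\ge0}e^{-(h+\eps)n}\,\#(f^nE\cap T).
\]
Distinct points of $T$ lie on disjoint unstable plaques, so by \eqref{e.vol} this measure is finite on bounded sets. For each $k\geq1$,
\begin{equation}\label{e.renew}
\omega^T_\eps(E)=\eps\sum_{n<k}e^{-(h+\eps)n}\#(f^nE\cap T)+e^{-(h+\eps)k}\,\omega^T_\eps(f^kE).
\end{equation}
By \eqref{e.count}, $\limsup_{\eps\to0}\omega_\eps^T(W(x)\cap Q)\le C$ for every $x$.

\begin{lemma}\label{l.margulis}
Fix a sequence $0<\eps_j\le2^{-j}$. For almost every $x$, the following hold.
\begin{enumerate}
\item[(a)] $\limsup_j\omega^T_{\eps_j}(O)>0$ for every neighborhood $O$ of $x$ in $W^u(x)$.
\item[(b)] There is a Radon measure $\nu$ on $W^u(x)$ with $\int\varphi\,d\nu=\limsup_j\int\varphi\,d\omega^T_{\eps_j}$ for all continuous, compactly supported $\varphi\ge0$. If $x\in Q$, the normalized restriction of $\nu$ to $W(x)\cap Q$ is the conditional measure of $\mu|_Q$ on that set.
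\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be the partition of Section~\ref{s.prelim}, with conditional measures $\mu_x$. Put $\Phi_\eps(x)=\omega^T_\eps(\xi(x))$ and
\[
N_k(x)=\sum_{n<k}\#(f^n\xi(x)\cap T).
\]
A typical orbit accumulates on $x_0$, so $N_k(x)>0$ for large $k$. Hence $0<\Phi_\eps<\infty$ almost everywhere. For fixed $k$, set
\[
p(x)=\mu_x\big((f^{-k}\xi)(x)\big),\qquad q_\eps(x)=e^{-(h+\eps)k}\,\frac{\Phi_\eps(f^kx)}{\Phi_\eps(x)}.
\]
Both functions are constant on the atoms of $f^{-k}\xi$. By \eqref{e.renew}, $q_\eps(x)$ is at most the proportion of $\omega^T_\eps|_{\xi(x)}$ carried by $(f^{-k}\xi)(x)$, and
\[
\int\frac{q_\eps}{p}\,d\mu_x\le1-\eps e^{-(h+1)k}\frac{N_k(x)}{\Phi_\eps(x)}.
\]

By \eqref{e.bad}, $\int\log p\,d\mu=-kh$. A measurable coboundary that is bounded above has integral zero \cite{LS82}. Since $q_\eps\le1$, this gives $\int\log q_\eps\,d\mu=-k(h+\eps)$. With $F(a)=a-1-\log a\ge0$, we obtain
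\begin{equation}\label{e.KL}
\int F(q_\eps/p)\,d\mu+\eps e^{-(h+1)k}\int\frac{N_k}{\Phi_\eps}\,d\mu\le k\eps .
\end{equation}

Put $\Phi=\limsup_j\Phi_{\eps_j}$. Fatou's lemma, applied to the second term of \eqref{e.KL}, shows that $\Phi>0$ almost everywhere. Since $(f^{-k}\xi)(x)\subset O$ for large $k$, part (a) follows from \eqref{e.renew}.

For typical $x\in Q$ and large $k$, we have $(f^{-k}\xi)(x)\subset W(x)\cap Q$, and so $\Phi(f^kx)<\infty$. The set $\{\Phi<\infty\}$ is forward invariant, because $q_\eps\le1$. By ergodicity it has full measure.

Since $\sum_j\eps_j<\infty$, the first term of \eqref{e.KL} shows that $q_{\eps_j}\to p$ almost everywhere, for every $k$. The atoms of $f^{-k}\xi$ of positive $\mu_x$-measure have total mass one, and their diameters tend to zero. Hence $\omega^T_{\eps_j}|_{\xi(x)}/\Phi_{\eps_j}(x)$ converges weakly to $\mu_x$.

Given $\varphi$, take $k$ such that its support lies in $(f^k\xi)(x)$. Then \eqref{e.renew} gives
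\[
\limsup_j\int\varphi\,d\omega^T_{\eps_j}=e^{kh}\,\Phi(f^{-k}x)\int\varphi\circ f^k\,d\mu_{f^{-k}x}.
\]
So the left side defines a Radon measure. On the interior of $(f^k\xi)(x)$, this measure is a positive multiple of the conditional measure of $\mu$ for $f^k\xi$. These interiors eventually contain $W(x)$, and (b) follows.
\end{proof}

Take $T=\widehat D\cap Q$ and $\eps_j=2^{-j}$. Call an unstable leaf \emph{good} if the formula in (b) defines a Radon measure on it, and denote that measure by $\nu^u$. By \eqref{e.renew}, the family of good leaves is invariant, and it contains the leaf of almost every point. Define good stable leaves and $\nu^s$ using $f^{-1}$ and $\widehat\Sigma$. On good leaves,
\begin{equation}\label{e.conf}
\nu^u(fE)=e^h\nu^u(E),\quad \nu^s(fE)=e^{-h}\nu^s(E),\quad \nu^u(W(x)\cap Q)\le C,\quad\nu^s(V(x)\cap Q)\le C.
\end{equation}
For Borel sets $E\subset Q$,
\begin{equation}\label{e.disint}
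\mu(E)=\int_Q\frac{\nu^u(E\cap W(x))}{\nu^u(Q\cap W(x))}\,d\mu(x)=\int_Q\frac{\nu^s(E\cap V(x))}{\nu^s(Q\cap V(x))}\,d\mu(x).
\end{equation}

\subsection{No plaque meets many plaques of the other kind}
For $y\in\bQ$, let
\[
\beta(y)=\mu\{x\in Q:V(x)\cap W(y)\ne\emptyset\}.
\]
This function is upper semicontinuous. By Proposition~\ref{p.generic}(a), it vanishes almost everywhere.

\begin{lemma}\label{l.noatom}
One has $\beta(y)=0$ for \emph{every} $y\in\bQ$. The same holds with stable and unstable plaques exchanged.
\end{lemma}

\begin{proof}
Suppose $\beta(y)>0$. Some large iterate of the set defining $\beta(y)$ meets $Q_{t_1/20}$ in positive measure. The stable plaques of the points of this intersection meet the corresponding iterate of $W(y)$ inside $Q'$, and that iterate meets $Q'$ in countably many plaques. After changing $y$, we thus have a set $Y\subset Q'$ of positive measure, lying on good stable leaves, such that for each $x\in Y$ the plaques $V(x)$ and $W(y)$ meet at a point $x'\in Q'$.

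Choose a compact set $G\subset Q'$ of positive measure, lying on good stable leaves, on which $\beta=0$ and $\nu^s(V(x)\cap Q)\ge c$.

Let $n$ be large and $x\in Y\cap f^{-n}G$. The plaque $W(f^nx')$ meets $\widehat D\cap Q$ at a point of $f^n(W(y)\cap Q)$. By \eqref{e.count}, at most $Ce^{nh}$ plaques arise in this way. Write them as $W(y_i)$, where the distance from $y_i$ to $G$ tends to zero with $n$, uniformly in $i$. Let $E_i$ be the set of points $f^nx$ for which $W(f^nx')=W(y_i)$.

If two points of $E_i$ lie on one stable plaque $V$, they have the same $x'$, because $V$ meets $W(y_i)$ only once. So $f^{-n}(E_i\cap V)$ lies in a single set $V(x')\cap Q$, and $\nu^s(E_i\cap V)\le Ce^{-nh}$ by \eqref{e.conf}. Every stable plaque that meets $E_i$ also meets $G$ and $W(y_i)$. Hence \eqref{e.disint} gives $\mu(E_i)\le Ce^{-nh}\beta(y_i)$. Summing over $i$,
\[
\mu(f^nY\cap G)\le C\max_i\beta(y_i)\longrightarrow0,
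\]
where we used upper semicontinuity and the compactness of $G$. This contradicts ergodicity.
\end{proof}

\subsection{A lower bound on an open set}

\begin{lemma}\label{l.lower}
For almost every $x\in Q$ and every open neighborhood $O\subset Q$ of $x$, there are $c>0$ and a neighborhood $U\subset O$ of $x$ such that, for all $y\in U$,
\[
\nu^u(W(y)\cap O)\ge c\ \text{ if }W^u(y)\text{ is good},\qquad \nu^s(V(y)\cap O)\ge c\ \text{ if }W^s(y)\text{ is good}.
\]
\end{lemma}

\begin{proof}
By symmetry we prove only the first bound. Put $T=\widehat D\cap Q$ and $T_0=\widehat D\cap Q'$. For a branch $\gamma$ of length $n$ through $B$, let $\hat\gamma=\{z\in\gamma:|(f^nz)^c|\le t_1/2\}$. This set is an arc, a point, or empty. Consider the measures
\[
\Pi_\eps=\eps\sum_{n\text{ large}}e^{-(h+\eps)n}\sum_{\gamma}\ \sum_{e\text{ endpoint of }\hat\gamma}\delta_e
\]
on the compact set $\Sigma$. Their masses are bounded, by Proposition~\ref{p.count}. Choose a subsequence $\eps_j$ of $(2^{-j})$ along which they converge to a measure $\Pi$.

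By Lemma~\ref{l.noatom} and Fubini's theorem, almost every $x\in Q$ satisfies $\Pi\{e:\Delta(x,e)=0\}=0$. Fix such an $x$ that also satisfies Lemma~\ref{l.margulis}(a) for $T_0$ and $(\eps_j)$. Take compact neighborhoods $O_1\subset\operatorname{int}O_2\subset O_2\subset O$ of $x$, and put
\[
2c=\limsup_j\omega^{T_0}_{\eps_j}(W(x)\cap O_1)>0.
\]
If $U$ is a sufficiently small convex neighborhood of $x$, the compact set
\[
K=\{e\in\Sigma:\Delta(y,e)=0\text{ for some }y\in\overline U\}
\]
satisfies $\Pi(K)<c$.

Let $w\in W(x)\cap O_1$ satisfy $f^nw\in T_0$, with $n$ large. Then $w\in V(\hat\gamma)$ for a branch $\gamma$, and distinct points $w$ give distinct branches. Suppose that no endpoint of $\hat\gamma$ is in $K$. As $U$ is connected, the intersection persists, so $W(y)$ meets $V(\hat\gamma)$ for every $y\in U$. The intersection point lies in $O_2$ if $U$ is small enough, uniformly in $\gamma$. Its $f^n$-image lies in $T$, because $f^n\hat\gamma$ passes at negligible distance from $T_0$ and has heights in $[-t_1/2,t_1/2]$. Consequently,
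\[
\omega^T_\eps(W(y)\cap O_2)\ge\omega^{T_0}_\eps(W(x)\cap O_1)-\Pi_\eps(K)-O(\eps).
\]
Taking upper limits along $\eps_j$ gives $\nu^u(W(y)\cap O)\ge c$.
\end{proof}

\section{Proof of Theorem \ref{t.B} and of the Main Theorem}\label{s.end}

We keep the setting of the last two sections. The following lemma is a variant of the construction of invariant center curves in \cite{HHU07}.

\begin{lemma}\label{l.arc}
Let $q\in Q$ be periodic and $0<\ell\le t_1$. There are $k\in\mathbb Z\setminus\{0\}$ and a center arc $I$ of length $\ell$, going upward from $q$, such that every point of $I$ converges under iteration of $f^k$ to one of finitely many fixed points of $f^k$ on $I$.
\end{lemma}

\begin{proof}
Let $g$ be a positive power of $f$ that fixes $q$ and preserves the orientation of $E^c(q)$. Let $\mathcal C$ be the set of center arcs going upward from $q$, possibly reduced to $q$, all of whose $g$-iterates have length at most $\ell$.

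We first show that the arcs of $\mathcal C$ are nested. Suppose that $\gamma,\gamma'\in\mathcal C$ agree up to a point $z$ and both continue beyond it. For $y$ in a short subarc of $\gamma'$ going upward from $z$, the plaque $W(y)$ meets $V(\gamma)$ at a point $y^*$ that depends continuously on $y$. For each $j\ge0$, both $g^jy$ and $g^jy^*$ lie within $10\ell$ of $q$. So the set of $y$ with $g^jy^*\in W(g^jy)$ is open and closed, and it contains $z$. Thus the forward $g$-orbits of $y$ and $y^*$ stay on common unstable plaques, which forces $y=y^*\in V(\gamma)$. Using $g^{-1}$, we also get $y\in W(\gamma)$. The two sheets have at most one common point at each height, so $y\in\gamma$. Hence $\gamma$ and $\gamma'$ agree beyond $z$, which proves nestedness.

It follows that $\mathcal C$ has a largest element $\gamma$, and that $g\gamma=\gamma$. By \eqref{e.per}, $g$ has finitely many fixed points. Every point of $\gamma$ converges to one of them under $g$, and to one of them under $g^{-1}$. If $\gamma$ has length $\ell$, take $I=\gamma$.

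Otherwise, the upper endpoint $p$ of $\gamma$ is a hyperbolic fixed point of $g$. Replacing $g$ by $g^{-1}$ if necessary, assume $\|Dg|_{E^c(p)}\|<1$. Extend $\gamma$ by a very short center arc $\sigma$ at $p$. The lengths of the forward iterates of $\sigma$ decrease to zero. Since $\gamma\cup\sigma\notin\mathcal C$, some arc $\gamma\cup g^{-j}\sigma$ with $j>0$ has length greater than $\ell$. Let $I$ be its initial subarc of length $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}]
Let $f$ satisfy \eqref{e.per} and Proposition~\ref{p.generic}, and suppose that $h^{su}(f)=h(f)$. An ergodic component $\mu$ of a measure attaining $h^{su}(f)$ then satisfies \eqref{e.bad}. We will contradict Lemma~\ref{l.noatom}.

Fix $\sigma>0$ much smaller than $t_1/\Theta$, and a regular point $x\in Q'$ satisfying Lemma~\ref{l.lower}. Apply that lemma twice. We get $c>0$ and open neighborhoods $U_2\subset U_1\subset Q'$ of $x$, with $U_1$ of diameter at most $\sigma/2$, such that on good leaves
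\begin{equation}\label{e.two}
\begin{aligned}
\nu^u(W(y)\cap Q)\ge c,&\quad \nu^s(V(y)\cap Q)\ge c&&(y\in U_1),\\
\nu^u(W(y)\cap U_1)\ge c,&\quad \nu^s(V(y)\cap U_1)\ge c&&(y\in U_2).
\end{aligned}
\end{equation}

Choose $x_+\succ x$ in $\supp\mu$ so close to $x$ that $B(x,10\ell)\subset U_2$, where $\ell=10|x_+-x|$. By \eqref{e.per}, there is a periodic point $q\prec x_+$ as close to $x$ as we like. Take $I$ and $k$ from Lemma~\ref{l.arc}. The situation is symmetric, so we may assume $k>0$. Put $g=f^k$.

For $y$ near $x_+$, the function $\Delta(y,\cdot)$ changes sign on $I$. So $W(y)$ meets $V(I)$ at a point $y'\in U_2$, and $g^jy'$ converges to one of finitely many fixed points. By Egorov's theorem, there are a fixed point $p\in U_2$ and a compact set $Y\subset U_2$ of positive measure, lying on good unstable leaves, such that $g^jy'\to p$ uniformly for $y\in Y$. For large $j$, put
\[
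E_j=\bigcup_{y\in Y}W(g^jy')\cap U_1 .
\]
We estimate $\mu(E_j)$ along each of the two foliations.

\smallskip
\emph{Along unstable leaves.} For $y\in Y$, the set $g^{-j}(W(g^jy')\cap U_1)$ is contained in $W(y)\cap Q$. By \eqref{e.conf} and \eqref{e.two}, its $\nu^u$-measure is at least $ce^{-jkh}$. Hence \eqref{e.disint} gives
\begin{equation}\label{e.low}
\mu(E_j)=\mu(g^{-j}E_j)\ge c\,e^{-jkh}\mu(Y).
\end{equation}

\emph{Along stable leaves.} Fix $j_0$ such that $d(f^ny',f^np)\le\sigma$ for all $n\ge j_0k$ and $y\in Y$. For $w\in E_j$ and $0\le i\le(j-j_0)k$, we then have $d(f^{-i}w,f^{-i}p)\le2\sigma$. Suppose that two points of $E_j$ lie on one stable plaque $V$. By induction on $i$, their $f^{-i}$-images are at stable distance at most $8\sigma$ throughout this range. So $g^{-(j-j_0)}(E_j\cap V)$ lies in $Q$ and in a single stable plaque. If $V$ is on a good leaf, \eqref{e.conf} gives $\nu^s(E_j\cap V)\le Ce^{-(j-j_0)kh}$. A stable plaque that meets $E_j$ meets $U_1$. So by \eqref{e.disint} and \eqref{e.two},
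\begin{equation}\label{e.up}
\mu(E_j)\le Ce^{-(j-j_0)kh}\,\mu\{w\in Q:V(w)\cap E_j\ne\emptyset\}.
\end{equation}

By \eqref{e.low} and \eqref{e.up}, the sets $\{w\in Q:V(w)\cap E_j\ne\emptyset\}$ have measure bounded away from zero. So a set of positive measure of points $w$ belongs to infinitely many of them. The sets $E_j$ accumulate only on $W(p)$, so $V(w)$ meets $W(p)$ for each such $w$. Thus $\beta(p)>0$, which contradicts Lemma~\ref{l.noatom}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\cU$ be the union of the open neighborhoods given by Theorem~\ref{t.A}, over all $f\in\PH^{1+}$ with $h^{su}(f)<h(f)$. Every $C^{1+}$ element of $\cU$ satisfies this inequality, so properties (1)--(3) follow from Theorem~\ref{t.A}. If $h^u(f)\ne h^s(f)$, then $h^{su}(f)\le\frac12(h^u(f)+h^s(f))<h(f)$, so $f\in\cU$.

By Theorem~\ref{t.B}, $\cU\cap\PH^r$ is $C^r$-dense for every integer $r\ge2$. The cases $r=1$ and $r=\infty$ follow, because $\cU$ is $C^1$-open and smooth diffeomorphisms are dense in each $\PH^r$.
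\end{proof}

\begin{proof}[Proof of Corollary \ref{c.C}]
By \cite{CP26}, each diffeomorphism in a $C^1$-open and dense subset of $\PH^1$ either has a proper quasi-attractor or has both strong foliations minimal. Transitivity excludes the first alternative. Intersect this subset with $\cU$.

Since $W^u$ is minimal, each unstable leaf crosses the stable manifold of every periodic orbit with negative center exponent. All such orbits are therefore homoclinically related, and $N^-_{\max}\le1$. In the same way $N^+_{\max}\le1$. By the Main Theorem, no ergodic m.m.e.\ has zero center exponent.
\end{proof}

\end{document}
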